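\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\def\Q{\mathbb Q}\def\C{\mathbb C}\def\PP{\mathbb P}\def\Gm{\mathbb G_m}
\def\F{\mathcal F}\def\M{\mathcal M}\def\X{\mathcal X}
\def\cL{\mathcal L}\def\W{\mathcal W}\def\cR{\mathcal R}
\def\sM{\mathscr M}\def\sG{\mathscr G}\def\sX{\mathscr X}
\def\av{\mathsf S}\def\fr{\mathfrak f}
\def\bb{\mathrm{bb}}\def\GIT{\mathrm{GIT}}
\DeclareMathOperator{\Proj}{Proj}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\Aut}{Aut}
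\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[K-moduli wall crossing and Mukai models]{K-Moduli Wall Crossing and Mukai Models for the Moduli Spaces of K3 Surfaces of Genus at Most Ten}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We carry out the Hassett--Keel--Looijenga program for the moduli space $\F_g$ of polarized K3 surfaces in every genus $3\le g\le10$. We construct an effective $\Q$-divisor $\Delta$, supported exactly on the Noether--Lefschetz divisors missed by Mukai's construction, such that
\[
R\bigl(\F_g,(1-t)\lambda+t\Delta\bigr)
\]
is finitely generated for all rational $t\in[0,1]$. For $0<t<1$, its $\Proj$ is a good moduli space of Gorenstein canonical Fano varieties with a linear system. These spaces connect the Baily--Borel compactification to Mukai's GIT quotient through finitely many walls, and the first of them is a small modification of the Baily--Borel compactification.

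The proof does not classify degenerations. It uses a general elephant theorem for semistable linear systems and a Torelli-type bound for singular Fano threefolds containing a fixed K3 surface.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Compactifications of the moduli spaces of K3 surfaces of low genus}

A polarized K3 surface can be described by its periods or by its equations, and each description leads to a compact moduli space. Let $\F_g$ be the coarse moduli space of primitively polarized K3 surfaces of degree $2g-2$ with at most Du Val singularities, and let $\lambda$ be its Hodge $\Q$-line bundle. Periods give the Baily--Borel compactification $\F_g^{\bb}=\Proj R(\F_g,\lambda)$.

For $3\le g\le10$, the general member of $\F_g$ is a complete intersection in a fixed Fano manifold $X_g$. This is classical for $g\le5$ and due to Mukai \cite{Muk88} for $g\ge6$. The equations are $r$ sections of $L_g=\mathcal O(k)$, where $-K_{X_g}\sim rL_g$ and $n:=\dim X_g=r+2$:
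\[
\begin{array}{c|cccccccc}
g&3&4&5&6&7&8&9&10\\ \hline
X_g&\PP^3&Q^3&\PP^5&V_5&\mathrm{OG}_+(5,10)&\Gr(2,6)&\mathrm{LG}(3,6)&G_2/P\\
k&4&3&2&2&1&1&1&1\\
r&1&1&3&1&8&6&4&3\\
p&33&28&17&21&7&8&9&10
\end{array}
\]
Here $V_5$ is the quintic del Pezzo threefold, $G_2/P$ is the adjoint variety, and $p$ is defined by $L_g^n=2p-2$. The equations give \emph{Mukai's model}
\[
\M^{\GIT}:=\Gr\bigl(r,H^0(X_g,L_g)\bigr)/\!/\Aut(X_g),
\]
which is birational to $\F_g^{\bb}$. Let $\F_g^\circ\subset\F_g$ be the locus of such complete intersections. Following Looijenga \cite{Loo03} and Laza--O'Grady \cite{LO19}, one expects to pass between the two compactifications by allowing automorphic forms to have poles of increasing order outside $\F_g^\circ$. We state this expectation as follows.

\begin{conj}[Hassett--Keel--Looijenga program]\label{conj}
There is an effective $\Q$-divisor $\Delta$ with support $\F_g\setminus\F_g^\circ$ such that $R(\F_g,\lambda+s\Delta)$ is finitely generated for every rational $s>0$. Its $\Proj$ has a modular interpretation and equals $\M^{\GIT}$ for large $s$.
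\end{conj}

In genus two, the comparison is due to Shah \cite{Sha80} and Looijenga \cite{Loo03}, and its modular interpretation to Ascher--DeVleming--Liu \cite{ADL24}. In genus three, the last authors proved the predictions of \cite{LO19} by classifying the K-semistable degenerations of pairs $(\PP^3,cS)$ \cite{ADL23}. Greer, Laza, Li, Si and Tian have announced work on the extension to Mukai's models, with predictions in genus four. To our knowledge, Conjecture~\ref{conj} was open for every $4\le g\le10$.

The program has also been realized for hyperelliptic quartics \cite{LO21}, for the ball quotient attached to curves of genus four \cite{ADLLZ}, and for rational elliptic surfaces by Hattori--Maeda \cite{HM1}. These results rely on explicit descriptions of the degenerate objects. For $g=7$, the analogous task would be to classify degenerations of a tenfold.

\subsection{A modular interpolation via linear systems}

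Hattori--Maeda \cite{HM1,HM2} obtain their interpolation by varying the weight of a linear system on $\PP^1$. We follow this idea on degenerations $(X,L)$ of $(X_g,L_g)$, using two linear systems. One is the $r$-dimensional space $W\subset H^0(X,L)$ of equations of the surface. The other is the complete linear system $|L|$.

Put $N=h^0(X,L)$ and fix a sufficiently small rational $\eta>0$. We call $(X,L,W)$ \emph{$t$-semistable} if the pair
\begin{equation}\label{eq:intro}
\Bigl(X,\ (1-t)\sum_{i=1}^r\dv(s_i)+t(1-\eta)\frac rN\sum_{j=1}^N\dv(s'_j)\Bigr)
\end{equation}
is K-semistable for all bases $(s_i)$ of $W$ and $(s'_j)$ of $H^0(X,L)$. Let $\sM_t$ be the normalized stack of $t$-semistable degenerations of triples on $X_g$. For rational $0<t<1$, it has a projective good moduli space $\M_t$.

Stability through basis-type divisors of linear series appears in \cite{Zhu21}, and the recent paper \cite{Lin26} constructs projective K-moduli spaces for weighted linear systems in general. We claim no novelty for the existence of such spaces. We include a short construction because we need a minimization property that comes with it. Our contribution is the comparison with automorphic forms.

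\subsection{Main results}

Throughout, $3\le g\le10$. Our first result proves Conjecture~\ref{conj}, with $s=t/(1-t)$.

\begin{thm}[Section \ref{sec:HKL}]\label{thm:main}
There is an effective $\Q$-divisor $\Delta$ on $\F_g$ with support $\F_g\setminus\F_g^\circ$ such that the bigraded ring $R(\F_g;\lambda,\Delta)$ is finitely generated and
\[
\M_t\cong\Proj R\bigl(\F_g,(1-t)\lambda+t\Delta\bigr)
\]
for every $t\in(0,1)\cap\Q$.
\end{thm}

The class of $\Delta$ is the tautological class $\kappa$ of \eqref{eq:classes}. The models fit together as follows.

\begin{thm}[Wall crossing; Theorem \ref{thm:small} and Section \ref{sec:HKL}]\label{thm:walls}
There are rational numbers $0=t_0<t_1<\dots<t_{l+1}=1$ such that $\sM_t$ is constant on each interval $(t_i,t_{i+1})$. For rational $t'_i$ in these intervals, there are projective birational morphisms
\[
\F_g^{\bb}\xleftarrow{\ \mu\ }\M_{t'_0}\longrightarrow\M_{t_1}\longleftarrow\M_{t'_1}\longrightarrow\cdots\longleftarrow\M_{t'_l}\cong\M^{\GIT}.
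\]
The morphism $\mu$ is an isomorphism over $\F_g$ and contracts no divisor. It is the small modification on which the closure of $\Delta$ becomes $\Q$-Cartier and relatively ample.
\end{thm}

In particular, Mukai's description extends to every K3 surface of these genera, including the Brill--Noether special ones.

\begin{cor}\label{cor:mukai}
Every $(S,H)\in\F_g$ is the base scheme of $W$, with $L|_S\cong kH$, for a triple $(X,L,W)$ in $\sM_{t'_0}$. The variety $X$ is a Gorenstein canonical degeneration of $X_g$. Exactly one such triple is a closed point of $\sM_{t'_0}$.
\end{cor}

The main difficulty is to show that $\mu$ has no exceptional divisor. Over the cusps, this follows from the next theorem. It is the reason for including $|L|$ in \eqref{eq:intro}.

\begin{thm}[General members; Theorem \ref{thm:elephant}]
If $(X,L,W)$ is $t$-semistable for some $t>0$, then $L$ is Cartier, $X$ has Gorenstein canonical singularities, and $r$ general members of $|L|$ meet in a K3 surface with Du Val singularities.
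\end{thm}

Over $\F_g$, we cut $X$ down to threefolds. Theorem~\ref{thm:torelli} shows that the canonical degenerations of a Fano threefold $V$ that contain a fixed anticanonical K3 surface depend on at most $\frac12b_3(V)$ parameters. For smooth threefolds this goes back to Beauville \cite{Bea04}; see \cite{KLPZ} for related work in genus twelve. In every column of the table, the threefold sections of $X_g$ satisfy $\frac12b_3(V)=r-1$. This is also the dimension of the space of hyperplanes in $W$, and a resultant then shows that $\mu$ is finite over $\F_g$.

We do not compute the walls, the coefficients of $\Delta$, or an explicit bound for $\eta$. We do not claim that our ray is the one used in \cite{LO19,ADL23} for $g=3$. Genus twelve, where the ambient threefold has moduli, is not treated.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} collects results on K-moduli and affine cones. Section~\ref{sec:stab} defines stability and fixes $\eta$. Section~\ref{sec:elephant} studies general members, and Section~\ref{sec:moduli} constructs $\M_t$. Section~\ref{sec:period} proves that $\mu$ is small. Section~\ref{sec:HKL} defines $\Delta$ and deduces the main results.

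\section*{Notations and convention}
We work over $\C$ and follow \cite{Kol13} for singularities of pairs.
\begin{enumerate}
\item We write $\Q$-line bundles additively. Angle brackets denote Deligne pairings.
\item We put $R(Y,D)=\bigoplus_{m\ge0}H^0(Y,\lfloor mD\rfloor)$ and $R(Y;D_1,D_2)=\bigoplus_{a,b\ge0}H^0(Y,\lfloor aD_1+bD_2\rfloor)$.
\item A \emph{valuation} is a positive multiple of the order along a prime divisor over the variety. Its log discrepancy is $A_X(v)$.
\item A \emph{pointed curve} $(B,0)$ is smooth, with local parameter $u$. We freely shrink it and pass to finite covers, normalizing orders by $\ord(u)=1$.
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

\subsection{K-stability and K-moduli}
Let $L$ be an ample $\Q$-Cartier Weil divisor on a klt projective variety $X$. For a nonzero subspace $U\subset H^0(X,L)$, let $\av_U(v)$ be the maximum, over all bases of $U$, of the average of $v$ on the basis. Every basis compatible with the filtration by $v$ attains it. Put
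\[
\av_1=\av_{H^0(L)},\qquad\av_\infty=\lim_{m\to\infty}\tfrac1m\av_{H^0(mL)}.
\]
Suppose that $\Gamma\ge0$ and $-(K_X+\Gamma)\sim_\Q aL$ with $a>0$. Then $(X,\Gamma)$ is K-semistable if and only if $A_X(v)-v(\Gamma)\ge a\av_\infty(v)$ for all $v$. This condition forces the pair to be klt. We refer to \cite{Xu25} for this criterion and for the following theorem, which is the work of many authors.

\begin{thm}\label{thm:Kmoduli}
K-semistability is open in families. K-semistable log Fano pairs of fixed dimension and volume, whose coefficients have a fixed denominator, form an $\mathsf S$-complete and $\Theta$-reductive Artin stack of finite type. Its good moduli space is projective, and the CM line bundle descends to an ample $\Q$-line bundle on it.
\end{thm}

\begin{thm}[Zhou \cite{Zho23}]\label{thm:zhou}
Fix $n$, $w$ and $I$. Consider klt Fano $n$-folds $X$ of volume $w$ with effective $\Q$-divisors $D,D'$ such that $I(K_X+D)\sim I(K_X+D')\sim0$. The closure of
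\[
\{(a,b)\in\Q^2_{\ge0}: a+b<1,\ (X,aD+bD')\text{ is K-semistable}\}
\]
is empty or a rational convex polytope, and only finitely many polytopes occur. The same holds with one divisor in place of two.
\end{thm}

\subsection{Minimization of the CM degree}
Let $f\colon\X\to B$ be a flat projective family of normal $n$-folds over a pointed curve. Let $\Gamma\ge0$ be horizontal, with $A=-(K_{\X/B}+\Gamma)$ relatively ample. We normalize the CM line bundle as
\[
\Lambda(\X,\Gamma)=-\frac{\langle A^{n+1}\rangle}{(n+1)A_b^n}.
\]
For families that agree over $B\setminus\{0\}$, these bundles agree there. Fix a nonzero rational section $e$ and let $d(\X,\Gamma)$ be its order at $0$. The next lemma is known, cf.~\cite{WX14,Hat24}. We prove the form that we use.

\begin{lem}\label{lem:CM}
\begin{enumerate}
\item If $(\X',\Gamma')$ has K-semistable central fiber, then $d(\X',\Gamma')\le d(\X,\Gamma)$ for every family $(\X,\Gamma)$ that agrees with it away from $0$.
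\item If the central fiber of $(\X,\Gamma)$ is klt and K-unstable, then after base change it can be replaced by another klt pair so that $d$ strictly decreases.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For divisible $m$, choose a local basis of $f'_*\mathcal O(mA')$ that becomes a basis of $f_*\mathcal O(mA)$ after multiplying its members by powers of $u$. Let $N_m$ be the rank. Let $\Xi'$ and $\Xi$ be the sums of the divisors of these bases, divided by $mN_m$. Then
\[
K_{\X/B}+\Gamma+\Xi\sim_\Q-\tfrac1{mN_m}f^*\det f_*\mathcal O(mA),
\]
and likewise on $\X'$. On a common resolution, $K_\X+\Gamma+\Xi$ therefore exceeds $K_{\X'}+\Gamma'+\Xi'$ by $\epsilon_m$ times the fiber. The Knudsen--Mumford expansion gives $\epsilon_m\to d(\X,\Gamma)-d(\X',\Gamma')$. The number $\epsilon_m$ is the log discrepancy of the divisor $X_0$ with respect to $(\X',\Gamma'+\Xi'+X'_0)$.

By K-semistability, \cite{BJ20} and inversion of adjunction \cite{Kaw07}, the pair $(\X',\Gamma'+\gamma_m\Xi'+X'_0)$ is lc for numbers $\gamma_m\le1$ tending to $1$. Hence
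\[
\epsilon_m\ge(1-\gamma_m^{-1})A_{\X',\Gamma'+X'_0}(X_0),
\]
and the right side tends to zero.

(2) The central pair has a special degeneration with negative Futaki invariant \cite{Xu25}. Embed $\X$ by a large multiple of $A$ so that this degeneration is induced by a one-parameter subgroup $\rho$. Let $z(u)$ be the point of a product of Hilbert and Chow schemes defined by $(\X,\Gamma)$. For $q\gg0$, coordinates that vanish at $z(0)$ do not contribute to the leading term of $\rho(u^{1/q})z(u)$. The limit of this arc is thus the special degeneration. The degree of any linearized line bundle changes by $1/q$ times its Hilbert--Mumford weight. For the CM line bundle, this weight is a positive multiple of the Futaki invariant.
\end{proof}

\subsection{Affine cones}
Suppose that $X$ is klt of dimension $r+2$ and that $-K_X\sim rL$, with $L$ an ample $\Q$-Cartier Weil divisor. Put $R=R(X,L)$ and $C=\Spec R$. Then $C$ is klt and Gorenstein, with $\omega_R\cong R(-r)$. For $s_1,\dots,s_r\in R_1$, put
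\[
D=\sum\dv(s_i),\qquad Q=\Spec R/(s_1,\dots,s_r).
\]
The pair $(X,D)$ is lc if and only if its cone $(C,D_C)$ is lc; see \cite[Sections 3.1 and 9.3]{Kol13}.

\begin{lem}\label{lem:cone}
\begin{enumerate}
\item If $(X,D)$ is lc, then $Q$ is a reduced Gorenstein threefold, and $(C,D_C)$ is snc at its generic points. The residue gives a $\Gm$-invariant generator of $\omega_Q$.
\item If $L$ is Cartier and the $s_i$ cut out a K3 surface $S$ with Du Val singularities, then $(X,D)$ is lc.
\item If $\Gm$ acts freely on $Q\setminus\{0\}$, then $L$ is Cartier.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that $r$ Cartier boundary divisors of an lc pair pass through a point. Then the point has codimension at least $r$, and in case of equality the pair is snc there \cite[18.22--18.23]{Kol92}. So the $s_i$ form a regular sequence, and the claims follow by adjunction.

(2) The $s_i$ form a regular sequence. Hence $Q$ is Cohen--Macaulay and equals the cone over $(S,L|_S)$, which is normal and lc. Repeated inversion of adjunction shows that $(C,D_C)$ is lc near the vertex. By homogeneity it is lc everywhere.

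(3) Outside $Q$, some function $s_i$ of weight one is nonzero. So $C\setminus\{0\}\to X$ is a $\Gm$-torsor.
\end{proof}

We also use the following remark. An effective $\Gm$-action on a normal variety that preserves a generator of the canonical sheaf is free in codimension one. Indeed, a nontrivial stabilizer along a divisor would act nontrivially on the generator.

\section{Semistable linear systems}\label{sec:stab}

\subsection{Mukai's models}
We use the following facts from \cite{SD74,Muk88,IP99,GLT15}.
\begin{itemize}
\item The variety $X_g$ is rigid, $\Aut(X_g)$ is semisimple, $L_g$ is very ample, and $N:=h^0(L_g)=p+r+1$.
\item A general member of $\F_g$ is cut out by a subspace $W\subset H^0(L_g)$ that is unique up to $\Aut(X_g)$.
\item Every member of Picard number one lies in $\F_g^\circ$. So a divisor in the complement is a Noether--Lefschetz divisor.
\item A smooth intersection $V$ of $r-1$ members of $|L_g|$ satisfies
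\begin{equation}\label{eq:b3}
b_3(V)=2(r-1).
\end{equation}
The values for $g=3,\dots,10$ are $0,0,4,0,14,10,6,4$.
\end{itemize}
Moreover, $X_g$ is K-polystable. It is homogeneous for $g\ne6$, and $V_5$ is treated in \cite{CS09}.

\subsection{Stability}

\begin{defn}
A \emph{triple} $(X,L,W)$ consists of a klt projective variety $X$, an ample $\Q$-Cartier Weil divisor $L$, and an $r$-dimensional subspace $W\subset R_1=H^0(X,L)$. We require that $-K_X\sim rL$ and $h^0(X,mL)=h^0(X_g,mL_g)$ for all $m\ge0$. The triple is \emph{of K3 type} if $L$ is Cartier and the base scheme of $W$ is a K3 surface with Du Val singularities.
\end{defn}

A \emph{framing} $\fr$ is a pair of ordered decompositions $W=\bigoplus\C s_i$ and $R_1=\bigoplus\C s'_j$. It defines
\[
D=\sum\dv(s_i),\qquad D'=\frac rN\sum\dv(s'_j),\qquad\Gamma_\fr=(1-t)D+t(1-\eta)D'.
\]
For rational $t\in[0,1]$, the triple is \emph{$t$-semistable} if
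\begin{equation}\label{eq:stab}
A_X(v)\ge r\bigl((1-t)\av_W(v)+t(1-\eta)\av_1(v)+t\eta\av_\infty(v)\bigr)\quad\text{for all }v.
\end{equation}
For $t>0$, this says that $(X,\Gamma_\fr)$ is K-semistable for every framing. For $t=0$, it says that $(X,D)$ is lc for every framing. By Lemma~\ref{lem:cone}(2), triples of K3 type are $0$-semistable.

We now choose $\eta$. Apply Theorem~\ref{thm:zhou} to all $(X,D,D')$, with $I=N$. Write the vertices of the resulting polytopes, other than $(1,0)$, as $(1-t',t'(1-\eta'))$ with $t'>0$. \emph{Fix a rational $\eta\in(0,1)$ smaller than every positive $\eta'$ that occurs.}

\begin{lem}\label{lem:edge}
If a triple is $t$-semistable for some $t>0$, then for every framing there is $t'\in(0,1]$ such that $(X,(1-t')D+t'D')$ is lc.
\end{lem}

\begin{proof}
Write $(1-t,t(1-\eta))$ as a convex combination of the vertices of the polytope of $(X,D,D')$. This expresses $\eta$ as a weighted average of the numbers $\eta'$. By the choice of $\eta$, some vertex has $t'>0$ and $\eta'=0$. The pair at that vertex is a limit of klt pairs, so it is lc.
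\end{proof}

We will twice combine this lemma with the inequality
\begin{equation}\label{eq:vertex}
(1-t')(r-1)+t'\,\frac{r(N-1)}N>r-1\qquad(t'>0).
\end{equation}

Theorem~\ref{thm:zhou} and the linearity of \eqref{eq:stab} in $t$ also give rational numbers $0=t_0<\dots<t_{l+1}=1$ with the following property. The set of $t$ for which a given triple is $t$-semistable is empty or equal to $[t_i,t_j]\cap\Q$ for some $i\le j$. We call the intervals $(t_i,t_{i+1})$ \emph{chambers}.

\subsection{Triples on the Mukai variety}

\begin{lem}\label{lem:Xg}
On $X_g$ we have $A(v)\ge r\av_1(v)$ and $A(v)\ge r\av_\infty(v)$ for all $v$. Hence a triple $(X_g,L_g,W)$ of K3 type is $t$-semistable for every $t$.
\end{lem}

\begin{proof}
The second inequality is K-semistability. For the first, we use an argument of Zhuang \cite{Zhu21}. Let $\delta$ be the least log canonical threshold of the divisors $D'$, and suppose that $\delta<1$.

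Take two valuations with $A=\delta r\av_1$, and choose a basis compatible with both. They are lc places of the lc Fano pair $(X_g,\delta D')$. Such a pair has a unique minimal lc center \cite{Amb03}, and all its lc places satisfy $A=\delta r\av_1$. So among the centers of these valuations there is a unique minimal one. It is invariant under $\Aut(X_g)$, which is impossible if $X_g$ is homogeneous.

On $V_5$, the proper invariant subvarieties are a rational normal sextic and its tangent surface \cite{MU83}. As a $\mathrm{PGL}_2$-module,
\[
H^0(L_g)=\mathrm{Sym}^{12}\oplus\mathrm{Sym}^8\oplus\mathrm{Sym}^0.
\]
The summands have multiplicities $0,1,2$ along the sextic. So $D'$ has multiplicity at most $11/23$ along either subvariety. Neither can be an lc center of $(V_5,\delta D')$.

The last assertion follows by interpolating between $t=0$ and $t=1$.
\end{proof}

\begin{lem}\label{lem:nodal}
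The triples $(X_g,L_g,W)$ that are not of K3 type form a subset of codimension at least two in the Grassmannian.
\end{lem}

\begin{proof}
Since $L_g$ is very ample, the pairs $(x,W)$ such that $W$ vanishes non-transversally at $x$ form an irreducible variety. Its image is a proper irreducible closed subset of the Grassmannian. A Lefschetz pencil on a smooth threefold section shows that this image contains a nodal surface. Being of K3 type is an open condition.
\end{proof}

\section{General members of semistable linear systems}\label{sec:elephant}

\begin{thm}\label{thm:elephant}
Let $(X,L,W)$ be $t$-semistable for some $t>0$. Then $L$ is Cartier, $X$ is Gorenstein and canonical, and $(X,L,W')$ is of K3 type for general $W'$.
\end{thm}

\begin{proof}
Take a log resolution $\pi\colon Y\to X$ with $\pi^*|L|=|M|+F$, where $|M|$ is free. Let $\varphi\colon Y\to\PP^{N-1}$ be the associated morphism. Lemma~\ref{lem:edge} gives $A_X(v)\ge r\,v(F)$ for all $v$. For general $D_1,\dots,D_r\in|L|$ with moving parts $M_i$, we can therefore write
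\begin{equation}\label{eq:crepant}
K_Y+T-E+\sum M_i=\pi^*\Bigl(K_X+\sum D_i\Bigr)\sim0.
\end{equation}
Here $T$ is reduced, $E$ is effective, integral and exceptional, and they have no common component. Steps 1--3 show that $T=0$. Suppose otherwise, and let $\Sigma$ be a minimal stratum of $T$.

\smallskip\noindent\emph{Step 1: $\varphi(\Sigma)$ spans $\PP^{N-1}$.}
Let $v$ be the order of vanishing along $\Sigma$. Then $A_X(v)=r\,v(F)$. Apply Lemma~\ref{lem:edge} to a framing compatible with $v$. We obtain
\[
v(F)\ge(1-t')\av_W(v)+t'\av_1(v),\qquad t'>0.
\]
Both averages are at least $v(F)$, so $\av_1(v)=v(F)$. Thus no member of $|M|$ contains $\Sigma$. Put $m=\dim\varphi(\Sigma)$, so that $1\le m\le r+1$.

Run the $(K_Y+T+\sum M_i)$-MMP over $X$. It contracts $E$ and is an isomorphism outside $E$ \cite[Section 3]{Bir12}. It ends with a dlt Calabi--Yau pair. No stratum of $T+\sum M_i$ lies in $E$. So each stratum, with the sub-boundary obtained from \eqref{eq:crepant} by adjunction, is crepant birational to a dlt Calabi--Yau pair with effective boundary.

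\smallskip\noindent\emph{Step 2: $m=r+1$.}
Suppose that $m\le r$. By Bertini's theorem, $Z=\Sigma\cap M_1\cap\dots\cap M_{m-1}$ is irreducible. By Step 1, its image is a curve of degree at least $N-m\ge3$. The reduced boundary on $Z$ is $\sum_{i\ge m}M_i|_Z$. It consists of at least three pairwise disjoint smooth divisors. The corresponding dlt Calabi--Yau pair is therefore plt, with at least three disjoint components in its reduced boundary. This contradicts \cite[Proposition 4.37]{Kol13}, which allows at most two.

\smallskip\noindent\emph{Step 3: $m=r+1$ is impossible.}
Now $\Sigma$ is a component of $T$ on which $M$ is big. The curve $Z=\Sigma\cap M_1\cap\dots\cap M_r$ carries the sub-boundary $-E|_Z$, which must be effective. Hence $E|_\Sigma\cdot M^r=0$, and the birational morphism
\[
\Sigma\longrightarrow\Sigma^*:=\Proj R(\Sigma,M)
\]
contracts $E|_\Sigma$. Since $K_\Sigma+rM\sim E|_\Sigma$, the variety $\Sigma^*$ is Gorenstein and canonical, and $-K_{\Sigma^*}\sim rM$. It is a del Pezzo variety of dimension $r+1$. Let $d$ be its degree. Then $h^0(\Sigma^*,M)=d+r$. A general surface section is a Du Val del Pezzo surface, so $d\le9$. Step 1 gives $N\le d+r$, that is,
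\[
p+1\le d\le9.
\]
This is already a contradiction unless $g=7$ or $8$.

In those two cases, $d\ge8$ and $\dim\Sigma^*\ge7$. By Fujita's classification, a normal del Pezzo variety of degree at least five that is not a cone has dimension at most six \cite[Sections 8--9]{Fuj90}. So $\Sigma^*$ is a cone with a vertex $x$ over a hyperplane section. That section has anticanonical class $(r-1)M$, so the blow-up of $x$ has log discrepancy $r-1$.

Choose a framing for which $r-1$ of the $s_i$ and $N-1$ of the $s'_j$, viewed as sections on $\Sigma^*$, vanish at $x$. By Step 1, none of them vanishes identically on $\Sigma^*$. Lemma~\ref{lem:edge} and adjunction to $\Sigma$ show that
\[
\bigl(\Sigma^*,(1-t')D|_{\Sigma^*}+t'D'|_{\Sigma^*}\bigr)
\]
is lc for some $t'>0$, where we restrict the moving parts. This contradicts \eqref{eq:vertex}. Hence $T=0$.

\smallskip\noindent\emph{Step 4: the general surface section.}
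Let $W'$ be spanned by the equations of the $D_i$, and put $Q=\Spec R/(W')$. By Lemma~\ref{lem:cone}(1), the components of $S=\bigcap D_i$ are two-dimensional lc centers of $(X,\sum D_i)$. Since $T=0$, they are birational images of components of $\widetilde S=\bigcap M_i$, and $X$ is smooth at their generic points.

Birationally, the generator of $\omega_Q$ is $\omega\wedge d\tau/\tau$ on $\widetilde S\times\Gm$, where $\dv(\omega)=E|_{\widetilde S}\ge0$. The only divisors on any model along which this form has a pole are $\tau=0$ and $\tau=\infty$. Neither has a center on $Q\setminus\{0\}$. So the Gorenstein scheme $Q\setminus\{0\}$ has no conductor and has canonical singularities. As $Q$ is Cohen--Macaulay, it is normal and irreducible.

The action on $Q$ is free in codimension one. Hence $R/(W')=R(S,L_S)$ for an ample Weil divisor $L_S$, and $S$ is klt with $K_S\sim0$. Since $Q$ is Cohen--Macaulay, $H^1(\mathcal O_S)=0$. Thus $S$ is a K3 surface with Du Val singularities. The Hilbert function of $R$ and Kawamata--Viehweg vanishing give
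\[
L_S^2=2p-2,\qquad\chi(L_S)=N-r=p+1.
\]
Let $\rho$ be the minimal resolution of $S$. The sheaf $\rho^*\mathcal O(L_S)/\text{torsion}$ is invertible, with direct image $\mathcal O(L_S)$ and no higher direct image. Write its class as $\rho^*L_S-Z$, with $Z$ exceptional. Riemann--Roch gives $\chi(L_S)=p+1+Z^2/2$, so $Z=0$ and $L_S$ is Cartier. By Lemma~\ref{lem:cone}(3), $L$ is Cartier. Then $X$ is Gorenstein and klt, hence canonical.
\end{proof}

\section{Moduli of semistable linear systems}\label{sec:moduli}

\subsection{The stacks and their line bundles}
Consider polarized Gorenstein canonical varieties $(X,L)$ with $-K_X\sim rL$ and with the Hilbert function of $(X_g,L_g)$. They form an Artin stack of finite type with affine diagonal. The rigid object $(X_g,L_g)$ is an open point of it. Let $\sX$ be the normalization of the closure of this point, with universal family $f\colon(\X,\cL)\to\sX$.

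Put $\cR_1=f_*\cL$ and $\mathcal K=f_*(\omega_f\otimes\cL^r)$. Let $\sG\to\sX$ be the Grassmann bundle of rank $r$ subbundles $\W\subset\cR_1$. It is normal and irreducible. On it we define
\begin{equation}\label{eq:classes}
\begin{gathered}
\lambda=\mathcal K-\det\W,\qquad
\kappa_1=\mathcal K-\frac rN\det\cR_1,\qquad
\kappa_\infty=\mathcal K-\frac{r\langle\cL^{n+1}\rangle}{(n+1)L^n},\\
\kappa=(1-\eta)\kappa_1+\eta\kappa_\infty,\qquad\Lambda_t=(1-t)\lambda+t\kappa.
\end{gathered}
\end{equation}
The scalar automorphisms of $L$ act trivially on all of these. On the open substack $\sG^\circ$ of triples of K3 type, adjunction identifies $\lambda$ with the Hodge bundle.

Suppose that line subbundles $\ell_i\subset\W$ and $\ell'_j\subset\cR_1$ form a framing at the generic point of the base. Expanding the Deligne pairing gives
\begin{equation}\label{eq:framedCM}
\Lambda(\X,\Gamma_\fr)=\Lambda_t+(1-t)\Bigl(\det\W-\sum\ell_i\Bigr)+t(1-\eta)\frac rN\Bigl(\det\cR_1-\sum\ell'_j\Bigr).
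\end{equation}

For $t>0$, let $\sM_t\subset\sG$ be the $t$-semistable locus. It is open, for the following reason. In the bundle of pairs of complete flags in $\W$ and $\cR_1$, the flags that admit no compatible K-semistable framing form a closed subset. The image of this subset in $\sG$ is closed. It equals the unstable locus, because a valuation violating \eqref{eq:stab} destabilizes every framing compatible with its filtrations.

\begin{lem}\label{lem:codim}
For $t>0$, the complement of $\sM_t\cap\sG^\circ$ in $\sM_t$ has codimension at least two.
\end{lem}

\begin{proof}
A prime divisor of $\sG$ either meets the Grassmannian over $(X_g,L_g)$ or is the preimage of a prime divisor of $\sX$. Apply Lemma~\ref{lem:nodal} in the first case and Theorem~\ref{thm:elephant} in the second.
\end{proof}

\subsection{Semistable fillings}
Let $x\colon B\setminus\{0\}\to\sG$ be a family over a punctured curve. A \emph{filling} of $x$ is an extension $(\X,\cL)$ over a finite cover of $B$, with klt central fiber and with $\cL$ ample and $\Q$-Cartier. We extend $\W$ by saturation.

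The sheaves $\cL^{[m]}$ are Cohen--Macaulay and have no higher direct images for $m\ge0$. So the central fiber is a triple. If it is $t$-semistable with $t>0$, then $\cL$ is Cartier by Theorem~\ref{thm:elephant}, and $x$ extends to a morphism $B\to\sG$.

The formulas \eqref{eq:classes} make sense for every filling. Fix a rational section $e$ of $\Lambda_t$, and let $d_t(\X)$ be its order at $0$. For a framing $\fr$ of $x$, formula \eqref{eq:framedCM} gives
\begin{equation}\label{eq:compare}
d(\X,\Gamma_\fr)\ge d_t(\X).
\end{equation}
Equality holds if $\fr$ extends to a framing of the central fiber. For $0<t<1$, it holds only then.

\begin{lem}\label{lem:min}
\begin{enumerate}
\item For $t>0$, a $t$-semistable filling minimizes $d_t$ among all fillings.
\item Let $0<t<1$. Suppose that $(\X,\Gamma_\fr)$ has K-semistable central fiber and that $d(\X,\Gamma_\fr)\le d_t(\X')$ for every filling $\X'$. Then $\fr$ extends to the central fiber, and $\X$ is $t$-semistable.
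\item Let $0<t<1$, and let $\fr$ be a framing of a $t$-semistable triple. Every K-semistable special degeneration of $(X,\Gamma_\fr)$ is again the pair attached to a framed $t$-semistable triple.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Two lattices in a vector space can be diagonalized simultaneously. So some framing extends over both of two given fillings. Apply Lemma~\ref{lem:CM}(1). This argument works for every value of $\eta$ in $(0,1]$.

(2) Taking $\X'=\X$ in the hypothesis shows that $\fr$ extends. Lift any framing of the central fiber to a framing $\fr'$ of $\X$, and put $\Gamma^a=(1-a)\Gamma_\fr+a\Gamma_{\fr'}$. On any filling, $d(\,\cdot\,,\Gamma^a)$ is affine in $a$. By \eqref{eq:compare}, $\X$ minimizes it for every $a\in[0,1]$.

The central pair is K-semistable for $a$ in a closed interval $[0,a_0]$. If $a_0<1$, then it is klt and K-unstable for rational $a$ slightly larger than $a_0$. This contradicts Lemma~\ref{lem:CM}(2).

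(3) The degeneration is a filling of the constant family, and its Futaki invariant is zero. By (1), it satisfies the hypothesis of (2).
\end{proof}

\subsection{Good moduli spaces}

\begin{thm}\label{thm:moduli}
For rational $0<t<1$, the stack $\sM_t$ has a normal projective good moduli space $\M_t$, on which $\Lambda_t$ descends to an ample $\Q$-line bundle. Every morphism $B\setminus\{0\}\to\sM_t$ has a $t$-semistable filling.
\end{thm}

\begin{proof}
\emph{Existence.} By \cite[Theorem A]{AHLH}, a separated good moduli space exists if $\sM_t$ is $\mathsf S$-complete and $\Theta$-reductive. Let $\mathfrak S$ be one of the two test stacks, over a DVR essentially of finite type, and consider a morphism $\mathfrak S\setminus\{0\}\to\sM_t$.

The bundles $\W$ and $\cR_1$ extend to $\mathfrak S$ and split into line bundles there. This gives a framing. By Theorem~\ref{thm:Kmoduli}, the resulting family of K-semistable pairs extends over $\mathfrak S$. The reflexive extension of $\cL$ is $\Q$-Cartier on a klt total space. Its reflexive powers are therefore Cohen--Macaulay and commute with base change.

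Apply Lemma~\ref{lem:min}(3) along a copy of $\Theta$ through $0$, over the algebraic closure of the residue field. It shows that $\W\to\cR_1$ is injective at $0$ and that the central triple is $t$-semistable. Theorem~\ref{thm:elephant} makes $\cL$ Cartier. The lift to the normalization extends because $0$ has codimension two. The extension is unique because the diagonal is affine.

\smallskip\noindent\emph{A map to a GIT quotient.}
The bundle of framings over $\sM_t$ has the affine fiber
\[
\mathrm{Fr}=(\mathrm{GL}_r\times\mathrm{GL}_N)/\Gm^{r+N}.
\]
It maps to the K-moduli stack of pairs, and $\Lambda$ pulls back to $\Lambda_t$. Choose $q$ sections of $m\Lambda$ that embed the K-moduli space. Their pullbacks form a section $\sigma$ of $m\Lambda_t$ with values in the bundle associated with a finite-dimensional representation $\mathbb V\subset\mathcal O(\mathrm{Fr})^{\oplus q}$. The center of $\mathrm{GL}_r\times\mathrm{GL}_N$ acts trivially on $\mathbb V$. Put $\mathbb H=\mathrm{SL}_r\times\mathrm{SL}_N$.

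For $x\colon B\setminus\{0\}\to\sM_t$ and a framing $\fr$, let $\X_\fr$ be a filling whose central pair is K-semistable. It exists by Theorem~\ref{thm:Kmoduli}. The chosen sections generate $m\Lambda$. In the trivialization by $e^m$, we therefore have
\begin{equation}\label{eq:height}
d(\X_\fr,\Gamma_\fr)=-\tfrac1m\ord\sigma(x)(\fr),
\end{equation}
where the order of a vector is the least order of its coordinates.

For $x\in\sM_t(\C)$, the vector $\sigma(x)$ is $\mathbb H$-semistable. Otherwise $\rho(u)\sigma(x)\to0$ for some one-parameter subgroup $\rho$. Frame the constant family by $\fr=\rho(u)^{-1}\fr_0$, and take $e$ constant. Then \eqref{eq:height} is negative, contrary to \eqref{eq:compare} and Lemma~\ref{lem:min}(1). We obtain a morphism
\[
\psi\colon\M_t\longrightarrow\PP(\mathbb V)/\!/\mathbb H.
\]
The pullback of the ample class to $\sM_t$ is a positive multiple of $\Lambda_t$.

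\smallskip\noindent\emph{Properness.}
Let $x\colon B\setminus\{0\}\to\sM_t$. We apply semistable reduction in GIT \cite[Lemma 5.3]{Mum77}. After base change, there are bases of $W$ and $R_1$ in which $u^{-a}\sigma(x)$ is regular with semistable reduction. An invariant that is nonzero on this reduction shows that $\ord\sigma(x)\le a$ in every other choice of bases.

Let $\fr$ be a general constant framing in the chosen bases. Then $d(\X_\fr,\Gamma_\fr)=-a/m$. Given any filling $\X'$, choose bases of its two lattices, and let $\fr'$ be a general constant framing in those bases. Lemma~\ref{lem:CM}(1) and \eqref{eq:height} give
\[
d_t(\X')=d(\X',\Gamma_{\fr'})\ge d(\X_{\fr'},\Gamma_{\fr'})\ge-a/m.
\]
By Lemma~\ref{lem:min}(2), the filling $\X_\fr$ is $t$-semistable. So $\M_t$ is proper.

\smallskip\noindent\emph{Ampleness.}
It remains to show that $\psi$ has finite fibers. Represent a point of the quotient by $\sigma_0\ne0$ with closed orbit, and fix $\fr_0$ with $\sigma_0(\fr_0)\ne0$. For $x$ in the fiber, choose bases, a scaling and a one-parameter subgroup $\rho$ such that $\rho(u)\sigma(x)\to\sigma_0$.

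For $\fr=\rho(u)^{-1}\fr_0$, the degree \eqref{eq:height} is zero. By Lemma~\ref{lem:min}(2), $x$ specializes in $\sM_t$ to a triple with a framing whose K-moduli point is $[\sigma_0(\fr_0)]$. By Lemma~\ref{lem:min}(3), it specializes further to a framed triple whose pair is the K-polystable representative $(X_0,\Gamma_0)$ of that point. This pair is independent of $x$. Each divisor $\dv(s_i)$ is bounded by $\Gamma_0/(1-t)$, so only finitely many triples arise.
\end{proof}

\begin{cor}\label{cor:extend}
Let $0<t<1$. Let $t^*=t$, or let $t^*$ be a rational point in the closure of a chamber containing $t$. For sufficiently divisible $m$, restriction gives
\[
H^0(\sG,m\Lambda_{t^*})=H^0(\sM_t,m\Lambda_{t^*}).
\]
\end{cor}

\begin{proof}
Since $\sG$ is normal, it suffices to exclude poles along pointed curves whose generic point lies in $\sM_t$. A section on $\sM_t$ is regular on a $t$-semistable filling. That filling minimizes $d_{t^*}$, by Lemma~\ref{lem:min}(1) and continuity in $t^*$. So the section is regular on every filling.
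\end{proof}

\section{The period map}\label{sec:period}

Write $\sM_+$ and $\M_+$ for the stack and the space in the first chamber. All triples in $\sM_+$ are $0$-semistable.

\subsection{Extension to the Baily--Borel compactification}
The next lemma does not use the Hilbert function, so it also applies to threefolds with $r=1$.

\begin{lem}\label{lem:period}
Let $(\X,\cL)\to B$ be a family of klt Fano $(r+2)$-folds with $-K_{\X/B}\sim_Br\cL$, and let $\W\subset f_*\cL$ be a subbundle of rank $r$. Suppose that the general fiber and its base surface are smooth. Suppose also that $(X_0,\sum\dv(s_i))$ is lc for some basis of $W_0$.
\begin{enumerate}
\item The bundle $\mathcal K-\det\W$ is the pullback of the Hodge $\Q$-line bundle of the Baily--Borel compactification, compatibly with the residue isomorphism away from $0$.
\item If the limit period is an interior point, then $L_0$ is Cartier and the base scheme of $W_0$ is the corresponding Du Val K3 surface.
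\end{enumerate}
\end{lem}

\begin{proof}
We may make any finite base change. Let $\mathcal Q$ be the subscheme of the relative affine cone cut out by $\W$, and let $\mathcal S$ be its $\Proj$. By Lemma~\ref{lem:cone}(1), $\mathcal Q$ is Gorenstein, with reduced central fiber and normal general fiber. So it is normal. Inversion of adjunction on the ambient cone, followed by adjunction, shows that $(\mathcal Q,Q_0)$ is lc.

The action on $\mathcal Q$ is free in codimension one. Hence $(\mathcal S,S_0)$ is lc, and $\mathcal Q$ is the cone over an ample Weil divisor. The residue of a generator of $\mathcal K-\det\W$ generates $\omega_{\mathcal S/B}$.

A Kulikov model is also lc with reduced central fiber and trivial relative canonical class. The two generators differ by a unit times $u^a$. Comparing the log discrepancies of a central component of each model gives $a=0$. The generator on the Kulikov model generates the canonical extension of the Hodge bundle. This proves (1).

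In (2), there is a family $\mathcal S'$ of polarized Du Val K3 surfaces with the same generic fiber. It is crepant birational to $\mathcal S$, and its central fiber is the only lc place of $(\mathcal S',S'_0)$. So the two families are isomorphic in codimension one. Their ample classes correspond, and hence they are isomorphic. Now apply Lemma~\ref{lem:cone}(3).
\end{proof}

Pull back to $\sM_+$ a system of modular forms that generates a very ample multiple of $\lambda$ on $\F_g^{\bb}$. By Lemma~\ref{lem:period}(1) and normality, the pullbacks are regular and have no common zero. We obtain a morphism
\[
\mu\colon\M_+\longrightarrow\F_g^{\bb}.
\]
It is birational by Mukai's uniqueness theorem. By Lemma~\ref{lem:period}(2), the preimage of $\F_g$ in the stack is $\sM_+\cap\sG^\circ$.

\subsection{Fano threefolds containing a fixed K3 surface}
Fix an irreducible family of pairs $(V,S)$, where $V$ is a smooth Fano threefold with $b_3(V)=2h$ and $S\in|-K_V|$ is smooth. Let $\mathscr P$ be the normalization of its closure in the K-moduli stack of pairs $(V,(1-\epsilon)S)$. Let $\mathcal P$ be its projective good moduli space.

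By Theorem~\ref{thm:zhou}, we can take $\epsilon>0$ so small that no wall lies in $[1-\epsilon,1)$. Then $(V,S)$ is lc for every object of $\mathscr P$. As above, Lemma~\ref{lem:period} gives a period morphism $\nu$ from $\mathcal P$ to the Baily--Borel compactification.

Every pair in the closure of the family with $V$ Gorenstein canonical and $S$ Du Val is K-semistable for this $\epsilon$; cf.~\cite{ADL23}. Indeed, write any effective $\Gamma\sim_\Q-K_V$ as $aS+\Gamma'$, with $a\le1$ and $S\not\subset\operatorname{Supp}\Gamma'$. On a fixed log resolution, the multiplicities of $\Gamma'$ and of its restriction to $S$ are bounded. Since $(V,S)$ is plt, the pair $(V,(1-\epsilon')S+\epsilon'\Gamma)$ is lc for all $\Gamma$ and all small $\epsilon'$. This gives K-semistability for $\epsilon'$, and hence for $\epsilon$.

\begin{thm}\label{thm:torelli}
The fibers of $\nu$ over interior points have dimension at most $h$.
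\end{thm}

\begin{proof}
Take a smooth chart $Y\to\mathscr P$ over the interior. Then $Y$ is normal, and it carries a family $(\mathcal V,\mathcal S)$ of Gorenstein canonical threefolds with Cartier Du Val K3 divisors. Let $Z\subset Y$ be a smooth locally closed subvariety that maps quasi-finitely into one fiber of $\nu$. We must show that $\dim Z\le h$.

After shrinking $Z$, choose a fiberwise log resolution $\widetilde{\mathcal V}\to\mathcal V_Z$ that is an isomorphism over the log smooth locus. Let $E$ be its reduced exceptional divisor and $\widetilde S$ the strict transform of $S$. The smooth loci
\[
U_z=(V_z\setminus S_z)^{\mathrm{sm}}=\widetilde V_z\setminus(\widetilde S_z\cup E_z)
\]
form a topologically locally trivial family. Let $\Omega$ be a local generator of $f_*\omega_{\mathcal V/Y}(\mathcal S)$. Since $(V_z,S_z)$ is canonical, the only pole of $\Omega$ on $\widetilde V_z$ is along $\widetilde S_z$.

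\smallskip\noindent\emph{Step 1: most periods are constant along $Z$.}
Fix $z\in Z$. A compact $3$-cycle $\gamma$ in $U_z$ lies in the smooth locus of the family. So it can be transported to all fibers over a small neighborhood of $z$ in $Y$. The period $\int_\gamma\Omega$ is holomorphic on that neighborhood.

By the theorem of Brieskorn and Artin, there is a finite cover $Y'$ of the germ $(Y,z)$ over which $\mathcal S$ has a simultaneous minimal resolution. We take $Y'$ irreducible and contractible. The residue of $\Omega$ then defines a holomorphic period vector $\varpi$ on $Y'$.

Choose a general point $y$ near $z$, so that $(V_y,S_y)$ is smooth, and put
\[
J=\ker\bigl(H_3(U_z,\Q)\to H_3(V_y,\Q)\bigr).
\]
This subspace has codimension at most $2h$. In $V_y\setminus S_y$, a class $\gamma\in J$ becomes the tube over a class $\alpha\in H_2(S_y,\Q)$. Hence
\[
\int_\gamma\Omega=2\pi i\,(\alpha,\varpi)
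\]
near a lift of $y$, and therefore on all of $Y'$.

The line $[\varpi]$ is constant on the preimage of $Z$. Pass to a general nearby point of $Z$ and rescale $\Omega$. We may then assume that $\varpi$ is constant along $Z$, and so are the periods $\int_\gamma\Omega$ for $\gamma\in J$. The image $I$ of
\begin{equation}\label{eq:GM}
T_zZ\longrightarrow H^3(U_z,\C),\qquad\partial\longmapsto\nabla_\partial[\Omega],
\end{equation}
thus lies in the annihilator of $J$. This is a subspace defined over $\Q$, of dimension at most $2h$.

\smallskip\noindent\emph{Step 2: $\dim I\le h$.}
By Griffiths transversality, $\nabla_\partial[\Omega]$ comes from $F^2H^3(\widetilde V_z\setminus\widetilde S_z)$. Its residue is zero, so by strictness it comes from $F^2H^3(\widetilde V_z)$. Thus $I$ lies in $F^2$ of a pure Hodge substructure of weight three. It follows that $I\cap\overline I=0$, and Step 1 gives $2\dim I\le2h$.

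\smallskip\noindent\emph{Step 3: the map \eqref{eq:GM} is injective for general $z$.}
This is a version of the infinitesimal Torelli argument in \cite{Amb05}. The image of $\nabla_\partial[\Omega]$ in
\[
\operatorname{gr}_F^2H^3(U_z)=H^1\bigl(\widetilde V_z,\Omega^2(\log(\widetilde S_z+E_z))\bigr)
\]
is the contraction of $\Omega$ with the logarithmic Kodaira--Spencer class of $\partial$. This defines an algebraic map of vector bundles on $Z$. Suppose that it is not generically injective. After shrinking $Z$ to an affine open subset, there is a nowhere vanishing vector field $\partial$ in its kernel.

On $\widetilde{\mathcal V}\setminus E$, contraction with $\Omega$ is an isomorphism from the relative sheaf $T(-\log S)$ to $\Omega^2(\log S)$. So the Kodaira--Spencer class vanishes there, and $\partial$ lifts to a vector field tangent to $\mathcal S$. This open set has complement of codimension at least two in the normal variety $\mathcal V_Z$. The vector field therefore extends to $\mathcal V_Z$. Its flow identifies the pairs along an integral curve of $\partial$. This contradicts the quasi-finiteness of $Z\to\mathcal P$.
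\end{proof}

\subsection{Threefold slices}
Let $(X,L,W)$ be of K3 type, with base surface $S$. A \emph{slice} is the base scheme $V$ of a hyperplane in $W$. It is a Gorenstein threefold that contains $S$ as an ample anticanonical divisor. It is canonical along $S$. So it is normal, and it has only finitely many non-canonical points.

Suppose that it has such a point. By Ishii's theorem \cite{Ish91}, a normal Gorenstein Fano threefold with non-empty finite non-rational locus is the projective cone over a polarized K3 surface. The rulings have $L$-degree one. The vertex is lc, and its embedding dimension is at least $p+1\ge8$. An lc local complete intersection threefold has embedding dimension at most six. So the vertex is not a local complete intersection point of $V$, or of $X$. In particular, if $X$ is smooth then all slices are canonical.

\begin{lem}\label{lem:slices}
Let $(X,L)$ underlie a $t$-semistable triple with $t>0$. For general $W$, all slices of $(X,L,W)$ are canonical.
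\end{lem}

\begin{proof}
For $r=1$ the only slice is $X$. Let $r\ge2$, and suppose that the lemma fails. Let $Z$ be the locus where $X$ is not a local complete intersection. It is disjoint from a general base surface, so $\dim Z\le r-1$.

For $x\in Z$, let $C_x$ be the union of the rational curves of $L$-degree one through $x$. By assumption, a general base surface lies in some $C_x$. Moreover, $p+1=N-r$ general points of $X$ lie on a general base surface. Indeed, $W$ is recovered from $p+1$ general points of $S$, because $R_1/W=H^0(S,L)$. So $\bigcup_{x\in Z}C_x^{p+1}$ is dense in $X^{p+1}$. Since $\dim Z\le7<p+1$, we must have $C_x=X$ for some $x$.

Choose a dominant generically finite morphism $\phi\colon\PP^1\times Y\to X$, with $Y$ smooth, whose curves have degree one and which maps $\{0\}\times Y$ to $x$. Since $X$ is canonical, the divisor $K_{\PP^1\times Y}-\phi^*K_X$ is effective. It has degree $r-2$ on the curves. Let $v$ be the restriction to $\C(X)$ of the order along $\{0\}\times Y$. Then $A_X(v)\le r-1$, and every section of $L$ vanishing at $x$ has $v\ge1$.

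Choose a framing with $r-1$ of the $s_i$ and $N-1$ of the $s'_j$ vanishing at $x$. Then Lemma~\ref{lem:edge} contradicts \eqref{eq:vertex}.
\end{proof}

\subsection{The first chamber}

\begin{thm}\label{thm:small}
The morphism $\mu\colon\M_+\to\F_g^{\bb}$ is an isomorphism over $\F_g$ and contracts no divisor.
\end{thm}

\begin{proof}
We first compute on $\sM_+\cap\sG^\circ$. Write $\equiv$ for equality modulo pullbacks from $\F_g$, and put
\[
\theta=\frac{\langle(\cL|_{\mathcal S})^3\rangle}{3L^n},\qquad\xi=\det\W-r\theta.
\]
Both $\theta$ and $\cR_1/\W=f_*(\cL|_{\mathcal S})$ come from the stack of K3 surfaces with an ample line bundle. A $\Q$-line bundle on that stack descends to $\F_g$ if the scalars act trivially on it. Hence $\det(\cR_1/\W)\equiv(N-r)\theta$. We also have
\[
\mathcal K\equiv\det\W,\qquad\langle\cL^{n+1}\rangle=L^n(3\theta+\det\W),
\]
because $\mathcal S$ is the zero scheme of a regular section of $\W^\vee\otimes\cL$. Substituting in \eqref{eq:classes} gives
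\begin{equation}\label{eq:xi}
\kappa_1\equiv\Bigl(1-\frac rN\Bigr)\xi,\qquad\kappa_\infty\equiv\frac3{n+1}\,\xi.
\end{equation}
So the ample class $\Lambda_t$ is a positive multiple of $\xi$, modulo pullbacks.

Let $\sM'\subset\sM_+\cap\sG^\circ$ be the open substack on which all slices are canonical. Its complement has codimension at least two. This follows from Lemma~\ref{lem:slices} and the description of prime divisors in the proof of Lemma~\ref{lem:codim}.

Let $\PP\to\sM'$ be the $\PP^{r-1}$-bundle of hyperplanes in $\W$, with universal quotient $\W\to\mathcal O(1)$. Take for $\mathscr P$ the stack attached to the threefold sections of $X_g$. The slices define a morphism $\PP\to\mathscr P$ compatible with the period maps. The computation \eqref{eq:xi}, applied to the slices, shows that the CM line bundle of $\mathscr P$ pulls back to a positive multiple of $\mathcal O(1)-\theta$, modulo pullbacks from $\F_g$.

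Fix $y\in\F_g$. By Theorem~\ref{thm:torelli} and \eqref{eq:b3}, we have $\dim\nu^{-1}(y)\le r-1$. So there are $r$ sections of a multiple of the CM line bundle with no common zero on $\nu^{-1}(y)$. Since $\nu$ is proper, they have no common zero over a neighborhood $U$ of $y$.

After shrinking $U$ and taking powers, their pullbacks are sections of $\mathcal O(m)-m\theta$ with no common zero on $\PP|_U$. On each fiber they are $r$ forms of degree $m$ on $\PP^{r-1}$. Their resultant is a nowhere vanishing section of
\[
m^r\det\W-rm^r\theta=m^r\xi
\]
on $\sM'|_U$. By normality, it extends to a nowhere vanishing section on $\sM_+|_U$. After shrinking $U$ again, the ample class $\Lambda_t$ is therefore torsion on $\mu^{-1}(U)$. So $\mu$ is finite over $U$. It is birational and $\F_g$ is normal, so it is an isomorphism there.

Finally, every prime divisor of the normal variety $\M_+$ is dominated by a prime divisor of $\sM_+$. By Lemma~\ref{lem:codim}, that divisor meets $\sG^\circ$. So no divisor of $\M_+$ maps to the boundary of $\F_g^{\bb}$.
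\end{proof}

\section{K-moduli wall crossing and the Hassett--Keel--Looijenga program}\label{sec:HKL}

\subsection{The divisor $\Delta$}
Since $\Aut(X_g)$ is semisimple, multiples of $\kappa_1$ and $\kappa_\infty$ are trivial on the open point of $\sX$. Let $e_1$ and $e_\infty$ be the resulting rational sections. Let $e=e_1^{1-\eta}e_\infty^\eta$ be the induced rational section of $\kappa$.

\begin{prop}\label{prop:Delta}
The section $e$ is regular on $\sX$, and it vanishes exactly where $X\not\cong X_g$.
\end{prop}

\begin{proof}
Take a pointed curve in $\sX$ whose generic fiber is $X_g$. After base change, the constant family is another filling, and $e_1$ and $e_\infty$ have order zero on it. By Lemma~\ref{lem:Xg}, it is $1$-semistable for every value of $\eta$ in $(0,1]$. Lemma~\ref{lem:min}(1) then shows that both sections have non-negative order on the given curve.

Suppose that $e_\infty$ has order zero. Then the given family minimizes the CM degree, so its central fiber is K-semistable by Lemma~\ref{lem:CM}(2). By separatedness of K-moduli, this fiber degenerates to the K-polystable variety $X_g$. Since $X_g$ is rigid, the fiber is isomorphic to $X_g$.
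\end{proof}

By Theorem~\ref{thm:small}, the good moduli space of $\sM_+\cap\sG^\circ$ is $\F_g$. The class $\kappa$ descends to it, because $\lambda$ and $\Lambda_t$ do. We define
\[
\Delta:=\dv(e)\quad\text{on }\F_g.
\]
This divisor is effective. By Lemma~\ref{lem:Xg}, every triple of K3 type on $X_g$ lies in $\sM_+$. Hence Proposition~\ref{prop:Delta} gives
\[
\operatorname{Supp}\Delta=\F_g\setminus\F_g^\circ.
\]

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $t$ and $t^*$ be as in Corollary~\ref{cor:extend}. A $t$-semistable triple of K3 type is also $0$-semistable, so it is semistable on all of $[0,t]$. We therefore have inclusions of dense open substacks
\[
\sM_t\cap\sG^\circ\subset\sM_+\cap\sG^\circ\subset\sG.
\]
By Lemma~\ref{lem:codim} and Corollary~\ref{cor:extend}, every section of $m\Lambda_{t^*}$ on the smallest of them extends to the largest. So all three have the same sections as $\sM_t$. Passing to good moduli spaces gives
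\begin{equation}\label{eq:sections}
H^0\bigl(\F_g,m((1-t^*)\lambda+t^*\Delta)\bigr)=H^0(\M_t,m\Lambda_{t^*})
\end{equation}
for sufficiently divisible $m$. For $t^*=t$, the class on the right is ample. This identifies $\M_t$ with the stated $\Proj$.

Now let $t$ lie in a chamber $(t_i,t_{i+1})$. We claim that the classes at both endpoints are semiample on $\M_t$. At an interior wall $t_j$, the inclusion $\sM_t\subset\sM_{t_j}$ induces a morphism $\M_t\to\M_{t_j}$, and $\Lambda_{t_j}$ is the pullback of an ample class. At $0$ we use $\mu$.

At $1$, every triple in the last chamber is $1$-semistable. By Lemma~\ref{lem:min}(1), it minimizes the order of $e$ along any curve through it with generic fiber $X_g$. That order is thus zero. By Proposition~\ref{prop:Delta}, we have $X\cong X_g$ throughout the last chamber, and $\Lambda_1=\kappa$ is trivial there. This proves the claim.

By \eqref{eq:sections}, a finite-index Veronese subring of the part of $R(\F_g;\lambda,\Delta)$ lying over a closed chamber is the section ring of two semiample divisors on $\M_t$. It is therefore finitely generated. There are finitely many chambers, and the graded domain $R(\F_g;\lambda,\Delta)$ is finite over such a Veronese subring. Hence it is finitely generated.
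\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:walls} and Corollary \ref{cor:mukai}]
The morphisms at the walls were constructed in the preceding proof. Since $\lambda$ is ample on $\F_g^{\bb}$ and $\Delta$ is effective, every $\M_t$ has the function field of $\F_g$. So these morphisms are birational.

In the last chamber, we have shown that
\[
\sM_t\subset[\Gr(r,H^0(L_g))/\Aut(X_g,L_g)]\subset\sG.
\]
On the middle stack, $\kappa$ is trivial and $\lambda$ is the Pl\"ucker class. By Corollary~\ref{cor:extend}, the section ring of $\Lambda_t$ agrees with Mukai's invariant ring up to passing to Veronese subrings. Thus $\M_t\cong\M^{\GIT}$.

In the first chamber, $\mu$ is small by Theorem~\ref{thm:small}. So the closure of $\Delta$ represents $\kappa$ on $\M_+$. This class is $\mu$-ample because $(1-t)\lambda+t\kappa$ is ample.

Finally, $\mu$ is an isomorphism over $\F_g$, and every fiber of a good moduli space contains exactly one closed point. Together with Lemma~\ref{lem:period}(2), this proves Corollary~\ref{cor:mukai}.
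\end{proof}

\end{document}
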